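# Pirogov–Sinai theory with quenched disorder, and the layering transitions of randomly pinned interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Gibbs phase rule for weakly disordered lattice systems at low temperature in dimension $d\ge3$, assuming the Peierls condition but no symmetry between the phases. We then settle Lacoin's question on layering transitions for the solid-on-solid (SOS) interface with disordered pinning. In $d\ge3$, arbitrarily weak disorder creates an infinite sequence of first-order transitions. In $d=2$ there is none.

## 1. Introduction

### 1.1 Previous work

Lacoin [L] showed that, near its critical point, the free energy of the low-temperature planar SOS model with disordered pinning is asymptotic to a piecewise affine function with infinitely many corners. He asked whether the free energy itself has these corners, as it does for homogeneous wetting [L2]. Choi [C] recently obtained the corresponding asymptotics for disordered wetting and left open whether the corners are rounded.

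Such a corner is a first-order transition between two phases that no symmetry relates, even in law. Without disorder, these transitions are the subject of Pirogov–Sinai theory [PS, Z]. With disorder, coexistence in $d\ge3$ is known for the random-field Ising model [I, BK], the random-field Potts model [DZ], and a general class of models with a local symmetry [CZLZ]. All these results rely on a symmetry in law. An extension of [BK] to the non-symmetric case was announced by Zahradník in the early 1990s (see [EFS, §B.4.4]), but I know of no published complete proof.

We prove such a theorem by a different method. Its constants are uniform in the number of phases, which allows us to treat interfaces.

**Conventions.** Distances and diameters are in the sup norm. Sites at distance 1 are *adjacent*, and connectivity refers to adjacency. *Edges* are nearest-neighbour pairs, and $\operatorname{per}W$ is the number of edges leaving $W$. Put
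$$B_x=x+\{-1,0,1\}^d,\qquad W^\circ=\{x:B_x\subset W\},\qquad \partial W=W\setminus W^\circ .$$
We use the following standard fact ([T], [FV, App. B.15]).

**(T)** If $W$ is finite and $W$, $W^c$ are connected, then $\partial W$ and $\partial(W^c)$ are connected.

### 1.2 The general theorem

Let $S$ be a finite set with an integer-valued metric $D$ whose balls of radius $r\ge1$ have at most $K^r$ points. Let $\emptyset\ne Q\subset S$ be the set of ground states. For $\phi:\mathbb Z^d\to S$ put
$$e_x(\phi)=\min_{q\in Q}\max_{y\in B_x}D(\phi_y,q).$$
Let $U_x(\phi)$ be a translation-invariant local energy depending on $\phi|_{B_x}$. Assume that $|U_x|\le Ke_x$, and that
$$\sum_xU_x(\phi)\ge K^{-1}\sum_xe_x(\phi)$$
whenever $\phi$ equals some $q\in Q$ off a finite set. For the discrete metric this is the usual Peierls condition. Finite-range interactions with periodic ground states reduce to this setting by grouping sites into blocks.

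The disorder is an i.i.d. family of random functions $\eta_x:S^{B_0}\to\mathbb R$, of arbitrary law, such that
$$\mathbb E\,e^{\|\eta_x\|_\infty/s}\le2\quad\text{for some }s\ge1 .$$
Put $w_x(\phi)=-\beta U_x(\phi)+\eta_x(\phi_{x+\cdot})$. Let $\mu^q_\Lambda$ be the Gibbs measure with weight $\exp\sum_x w_x$ and $\phi=q$ off $\Lambda$.

Let $\mathcal C_x$ be the component of $x$ in $\{\phi\ne q\}$. Call $q$ **stable** (with parameter $\delta$) if, for all boxes $\Lambda$, sites $x$ and $r\ge1$,
$$\mathbb E\mu^q_\Lambda[D(\phi_x,q)]\le\delta,\qquad \mathbb E\mu_\Lambda^q(\operatorname{diam}\mathcal C_x\ge r)\le e^{-r^{1/8}}.\tag{1}$$

**Theorem 1.** Let $d\ge3$. There are $C_0,c_0>0$, depending only on $d$ and $K$, such that if $\beta\ge C_0s$, then some $q\in Q$ is stable with $\delta=e^{-c_0\beta/s}$.

For a Hamiltonian perturbed by $\epsilon$ times a fixed disorder, the hypothesis says that $1/\beta$ and $\epsilon$ are both small. Stability is a closed condition, so Theorem 1 forces coexistence wherever the stable phase changes. To make this precise, add $\sum_{m\in Q}\lambda_m1_{\{\phi_x=m\}}$ to $w_x$, and let $f(\lambda)$ be the quenched free energy.

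**Corollary 2 (Gibbs phase rule).** Let $d\ge3$. There are $C_1,C_2,c_1>0$, depending only on $d$ and $K$, with the following property. Let $\beta\ge C_1s$, $a=C_2s$, $\delta=e^{-c_1\beta/s}$ and $\Sigma=\{\lambda\in[-a,0]^Q:\max_m\lambda_m=0\}$.

1. Every nonempty $P\subset Q$ is the set of stable phases at some $\lambda\in\Sigma$.
2. There is exactly one $\lambda^*\in\Sigma$ at which all phases are stable. If $q$ is stable at $\lambda^*+t\in\Sigma$, then $t_q\ge\max_mt_m-4\delta\|t\|_\infty$.
3. If $q$ is stable at $\lambda$, then $f$ has a subgradient at $\lambda$ within $\ell^1$-distance $2\delta$ of the $q$-th unit vector. Almost surely there is a Gibbs state in which $q$ has mean density at least $1-\delta$.

For example, the Ising model in a weak random field of *any* law with an exponential moment has, at low temperature, a first-order transition at some value of the uniform field.

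### 1.3 The pinned interface

As in [L], let $(\omega_x)$ be i.i.d. and non-constant, with all exponential moments finite. For $\alpha>0$ put $\xi_x=e^{\alpha\omega_x}/\mathbb Ee^{\alpha\omega_x}$ and $v=\operatorname{Var}\xi_x$. A function $\phi:\mathbb Z^d\to\mathbb Z$ equal to $n$ off a finite set $W$ has weight
$$e^{-\beta H(\phi)}\prod_{x\in W:\ \phi_x=0}e^h\xi_x,\qquad H(\phi)=\sum_{\text{edges }xy}|\phi_x-\phi_y| .$$
Sites with $\phi_x=0$ are *contacts*. Let $f(h)$ be the quenched free energy, and $f_0=f_0(\beta)$ the free energy without contact weights. By [L, §2.2], $f$ is convex, nondecreasing, independent of $n$, and equal to $f_0$ for $h\le0$. Put $h_c=\inf\{h:f(h)>f_0\}$ and $J=e^{-2d\beta}$.

**Theorem 3.** Let $d\ge3$, $\alpha_0>0$ and $0<\varepsilon<1/2$. There is $\beta_0$ such that the following holds for $\beta\ge\beta_0$ and $0<\alpha\le\alpha_0$. We have $h_c=0$, and there is a sequence $h_{n_0}>h_{n_0+1}>\cdots$ tending to $0$ such that, for $n>n_0$:

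1. $(1-\varepsilon)\frac v2J^n\le h_n\le(1+\varepsilon)\frac v2J^n$.
2. For $0<h\le h_{n_0}$, the height $n$ is stable if and only if $h_n\le h\le h_{n-1}$. Here $D(a,b)=|a-b|$ and $\delta=e^{-c\beta}$, with $c>0$ independent of $\beta$.
3. $(1-\varepsilon)J^n\le f'(h_n+)\le f'(h_{n-1}-)\le(1+\varepsilon)J^n$.

So at each $h_n$ the heights $n$ and $n+1$ coexist, and the contact density jumps by a factor of about $e^{2d\beta}$.

**Theorem 4.** Let $d=2$. For all $\alpha,\beta>0$, $f$ is continuously differentiable on $(h_c,\infty)$. The same holds for the wetting model, in which $\phi\ge0$.

For large $\beta$ we have $f(h_c+u)-f_0=O(u^2)$, by [L] for pinning and by [C] for wetting. So in their regime $f$ is $C^1$ on all of $\mathbb R$, and every corner is rounded. Theorem 4 follows the strategy of Aizenman and Wehr [AW]. The additional work is to handle unbounded boundary interactions and disorder laws with atoms.

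**Idea of the proof of Theorem 1.** We use truncated ensembles as in [Z], and chaining inside a Peierls argument as in [FFS, DZ]. The difficulty is that $\log Z(W)$ has no evident increment bounds as a function of the set $W$. We use superadditivity to bound it above by a conditional expectation $\mathbb E[G\mid\eta_W]$ of a single function $G$, plus a deterministic term. Conditional expectations can be chained, and an entropy inequality controls the deterministic term. We then arrange the Peierls argument so that lower bounds are needed only in expectation.

## 2. Two lemmas

In Sections 2 and 3, $C$ and $c$ depend only on $d$ and $K$. A function $G$ of finitely many $\eta_x$ is *Lipschitz* if $|G(\eta)-G(\eta')|\le\sum_x\|\eta_x-\eta'_x\|_\infty$. Note that $\mathbb E\|\eta_x\|_\infty\le s$. We write $\operatorname{Ent}$ for Shannon entropy.

### 2.1 Truncated ensembles

For $m\in Q$, a site $x$ is *$m$-correct* if $\phi\equiv m$ on $B_x$. It is *incorrect* if it is $m$-correct for no $m$. Let $N^m(\phi)$ be the set of sites that are not $m$-correct.

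Let $\Omega^m_R(W)$ be the set of $\phi$ such that $N^m(\phi)\subset W^\circ$ and every component of $N^m(\phi)$ has diameter at most $R$. The first condition says that $\phi=m$ off $W^{\circ\circ}$. Put
$$Z^m_R(W)=\sum_{\phi\in\Omega_R^m(W)}\exp\sum_{x\in W}w_x(\phi),$$
and let $\mu^m_{R,W}$ be the associated measure. Then $\log Z^m_R(W)$ is a Lipschitz function of $\eta_W$.

For disjoint $W_1,W_2$, the sets $W_1^\circ$ and $W_2^\circ$ are not adjacent. Gluing configurations gives
$$Z^m_R(W_1\cup W_2)\ge Z_R^m(W_1)Z^m_R(W_2).\tag{2}$$
Hence $f^m(R)=\lim|\Lambda|^{-1}\mathbb E\log Z^m_R(\Lambda)$ exists along cubes. It is nondecreasing in $R$.

Call $(m,R)$ *rigid* if $\mathbb E\mu^m_{R,\Lambda}[D(\phi_x,m)]\le s/\beta$ for all boxes $\Lambda$ and all $x$.

**Lemma 5.** Let $\beta\ge s$ and let $(m,R)$ be rigid. Then $|f^m(R)|\le Cs$, and for every finite $W$,
$$\mathbb E\log Z^m_R(W)\ge f^m(R)|W|-Cs|\partial W|.\tag{3}$$
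For every box $\Delta$ there is a Lipschitz $G$ such that, for all $W\subset\Delta$ and all $\eta$,
$$\log Z^m_R(W)\le f^m(R)|W|+Cs|\partial W|+\mathbb E[G\mid\eta_W]-\mathbb EG.\tag{4}$$

*Proof.* Write $Z=Z^m_R$. Let $\emptyset\ne W\subset\Delta\subset\Lambda$ with $\Lambda$ a cube, and put $F_\Lambda=\log Z(\Lambda)$. Sample $\eta$, and then sample $\phi$ from $\mu^m_{R,\Lambda}$. Using the lexicographic order, define
$$g_x=\operatorname{Ent}\big(\phi_x\mid(\phi_y)_{y<x},\eta\big)+\mathbb E\,w_x(\phi).$$
By the chain rule, $\sum_{x\in\Lambda}g_x=\mathbb EF_\Lambda$.

Comparison with the law proportional to $(2K)^{-D(\cdot,m)}$ gives $\operatorname{Ent}(\phi_x)\le C$. Also $|U_x|\le K\sum_{y\in B_x}D(\phi_y,m)$, so rigidity gives $\mathbb E|w_x(\phi)|\le Cs$. Thus $|g_x|\le Cs$ and $|f^m(R)|\le Cs$.

Let $A$ be $W$ or $\Lambda\setminus W$. Let $\phi^A$ equal $\phi$ on $A^{\circ\circ}$ and $m$ elsewhere, so that $\phi^A\in\Omega^m_R(A)$. The Gibbs variational principle, applied for each $\eta$, gives
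$$\mathbb E\log Z(A)\ge\operatorname{Ent}(\phi^A\mid\eta)+\sum_{x\in A}\mathbb Ew_x(\phi^A)\ge\sum_{x\in A}g_x-Cs|\partial W|.\tag{5}$$
For the second inequality, conditioning reduces entropy, so $\operatorname{Ent}(\phi^A\mid\eta)$ is at least the sum over $A^{\circ\circ}$ of the entropy terms in $g_x$. All nonzero omitted entropy terms, and all sites of $A$ with $w_x(\phi^A)\ne w_x(\phi)$, lie within distance 3 of $\partial W$. Each costs at most $Cs$.

Now take the conditional expectation given $\eta_W$ in $\log Z(W)+\log Z(\Lambda\setminus W)\le F_\Lambda$. Using (5) for $\Lambda\setminus W$, we get
$$\log Z(W)\le\mathbb E[F_\Lambda\mid\eta_W]-\mathbb EF_\Lambda+\sum_{x\in W}g_x+Cs|\partial W|.\tag{6}$$

Average (6), and (5) with $A=W$, over all cubes $\Lambda\supset\Delta$ of side $L$. Since the $g_x$ are bounded, for each $x\in\Delta$ the average of $g_x$ tends to $f^m(R)$ as $L\to\infty$. Choose $L$ so that these errors are at most $1/|\Delta|$, and let $G$ be the average of the $F_\Lambda$. ∎

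### 2.2 Chaining

Let $\mathcal A$ be a finite set with a distinguished point $o$ and an integer-valued metric whose balls of radius $r\ge1$ have at most $(3K)^r$ points. For $\tau:\mathbb Z^d\to\mathcal A$, a *jump* is an edge whose endpoints have different values. The *variation* of $\tau$ is the sum of the distances across all edges.

Let $\mathcal T_n$ be the set of $\tau$ such that:

- $\tau=o$ off a finite set, and $\tau$ has variation at most $n$;
- some connected set $T\ni0$ with $|T|\le n$ contains an endpoint of every jump.

Given Lipschitz functions $(G_a)_{a\in\mathcal A}$, put
$$X(\tau)=\sum_{a}\big(\mathbb E[G_a\mid\eta_{\tau^{-1}(a)}]-\mathbb EG_a\big)-(G_o-\mathbb EG_o).$$

**Lemma 6.** Let $d\ge3$. Then $|\mathcal T_n|\le e^{Cn}$, and for $t\ge C$,
$$\mathbb P\Big(\max_{\tau\in\mathcal T_n}X(\tau)>tsn\Big)\le e^{-ctn^{1/8}} .$$

*Proof.* **Increments.** Suppose $\tau$ and $\tau'$ differ exactly at $x_1,\dots,x_k$. Put $A_i=\mathbb Z^d\setminus\{x_{i+1},\dots,x_k\}$. By independence,
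$$M_i=\sum_a\big(\mathbb E[G_a\mid\eta_{\tau^{-1}(a)\cap A_i}]-\mathbb E[G_a\mid\eta_{\tau'^{-1}(a)\cap A_i}]\big)$$
is a martingale for the filtration $\sigma(\eta_{A_i})$. It runs from $M_0=0$ to $M_k=X(\tau)-X(\tau')$. Only two terms change at step $i$, so $|M_i-M_{i-1}|\le2\|\eta_{x_i}\|_\infty+2s$. Using $e^u\le1+u+u^2e^{|u|}$, we obtain
$$\mathbb E\,e^{\theta(X(\tau)-X(\tau'))/s}\le e^{C\theta^2k}\qquad(0\le\theta\le1/4).\tag{7}$$

**Coarse graining.** Let $\tau\in\mathcal T_n$ and $\ell=2^j$. For $u\in\{0,\dots,\ell-1\}^d$ put $\tau^{(j)}(x)=\tau(\ell\lfloor x/\ell\rfloor+u)$.

For any $y$, at most $\|y\|_1n$ sites $x$ have $\tau(x+y)\ne\tau(x)$. So for uniform $u$, the mean number of sites where $\tau^{(j)}\neq\tau$ is at most $Cn\ell$. A given edge lies on an axis-parallel line through $u+\ell\mathbb Z^d$ with probability $\ell^{1-d}\le\ell^{-2}$. So $z\mapsto\tau(\ell z+u)$ has mean variation at most $n\ell^{-2}$.

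By Markov's inequality, we can fix $u=u(\tau,j)$ so that these two quantities are at most $3Cn\ell$ and $N=\lfloor3n\ell^{-2}\rfloor$. Then $\tau^{(0)}=\tau$, and $\tau^{(j)}\equiv o$ as soon as $4^j>3n$.

**Counting.** Suppose $4^j\le3n$. Each jump of $z\mapsto\tau(\ell z+u)$ corresponds to a segment of length $\ell$ containing a site of $T$. List these sites in the order in which a walk from $0$ around a spanning tree of $T$ visits them. Pad the list to length $N$ by repetition.

The increments of the list form a vector in $\mathbb Z^{dN}$ of $\ell^1$-norm at most $2dn$. The number of such vectors is at most
$$e^{2dn/\ell^2}\Big(\sum_{i\in\mathbb Z}e^{-|i|/\ell^2}\Big)^{dN}\le e^{2dn/\ell^2}(3\ell^2)^{dN}.$$
Given $u$ and the list, there are at most $2dN$ candidate segments. There are at most $2^{(2d+1)N}$ ways to assign jump sizes to them, and then at most $(3K)^N$ ways to choose the values. Including the $\ell^d$ choices of $u$, there are at most $\exp(C(j+1)n4^{-j})$ possibilities for $\tau^{(j)}$. The case $j=0$ bounds $|\mathcal T_n|$.

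**Summation.** Apply (7) to $\tau^{(j)}$ and $\tau^{(j+1)}$, with $k\le Cn2^j$ and $\theta=2^{-3j/2}/4$. The probability that $X(\tau^{(j)})-X(\tau^{(j+1)})>tsn2^{-j/4}/7$ for some $\tau$ is at most
$$\exp\big(C(j+1)n4^{-j}-tn2^{-7j/4}/28\big)\le\exp\big(-tn2^{-7j/4}/56\big)$$
for $t\ge C$. Sum over the $j$ with $4^j\le3n$, for which $n2^{-7j/4}\ge n^{1/8}/3$. Since $\sum_j2^{-j/4}<7$ and $X$ vanishes at the constant map $o$, the lemma follows. ∎

## 3. Proof of Theorem 1 and Corollary 2

### Step 1. Eliminating phases scale by scale

Put $\kappa=\beta/(8K)$, $R_k=2^k$ and $Q_0=Q$. Define
$$\bar f_k=\max_{m\in Q_k}f^m(R_k),\qquad Q_{k+1}=\{m\in Q_k:f^m(R_k)\ge\bar f_k-\kappa/R_k\}.$$
A maximiser always survives. Hence the sets $Q_k$ are nonempty and $\bar f_k$ is nondecreasing.

**Claim.** For $q\in Q_k$, the measures $\mu^q_{R_k,\Lambda}$ satisfy (1).

The claim proves the theorem. Indeed, $\bigcap_kQ_k\neq\emptyset$ because $Q$ is finite, and $\mu^q_{R_k,\Lambda}=\mu^q_{\Lambda^{\circ\circ}}$ for large $k$.

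We take $C_0$ large enough that $\delta\le s/\beta$, so the claim implies rigidity. We argue by induction on $k$, using only rigidity at earlier scales. For $k=0$ the ensemble contains only the constant configuration.

Let $k\ge1$ and $q\in Q_k$. For $m\in Q$, let $j$ be the largest index at most $k-1$ with $m\in Q_j$, and put $r_m=R_j$ and $f^m=f^m(r_m)$. Each $(m,r_m)$ is rigid.

If $j<k-1$, then $f^m\le\bar f_{k-1}-\kappa/r_m$. If $j=k-1$, then $f^m\le\bar f_{k-1}$. Moreover $f^q\ge\bar f_{k-1}-\kappa/R_{k-1}$. In all cases,
$$f^m-f^q\le2\kappa/R_{k-1}-\kappa/r_m.\tag{8}$$

Fix a box $\Lambda$ and write $\mu=\mu^q_{R_k,\Lambda}$. By translation it suffices to treat $x=0$.

### Step 2. The skeleton

Let $\phi\in\Omega^q_{R_k}(\Lambda)$ with $\phi_0\ne q$. *Contours* are the components of the set of incorrect sites, and *cells* are the components of the set of correct sites. Each cell carries a single label $m\in Q$.

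Let $E$ be a connected union of cells and contours that contains the infinite cell and every cell adjacent to one of its contours. Call the components of $E^c$ *islands*.

An island $I$ is finite and has connected complement. The sites of $\partial(I^c)$ are correct, and those of $\partial I$ are incorrect. By (T), $\partial(I^c)$ lies in one cell, with label $m(I)$, and $\partial I$ lies in one contour $\gamma(I)\subset I$. Also $\phi=m(I)$ on both boundaries.

To *open* $I$ is to add $\gamma(I)$ and its adjacent cells to $E$. This preserves the stated properties of $E$.

Start with $E$ equal to the infinite cell, and let $V$ be the island containing $0$. Since $\partial V$ is a connected subset of $N^q(\phi)$, we have $V\subset\Lambda$ and $\operatorname{diam}V\le R_k$. Repeatedly open the islands $I\subset V$ for which
$$0\in I\quad\text{or}\quad\operatorname{diam}I>r_{m(I)},$$
until none is left. The *skeleton* $\psi$ is obtained by replacing $\phi$ with $m(I)$ on every remaining island $I$, including those outside $V$.

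For $x$ in the final set $E$, we have $\psi=\phi$ on $B_x$. Every site of a remaining island $I$ is $m(I)$-correct for $\psi$. Therefore:

- $\psi_0=\phi_0$;
- the set $\Gamma$ of incorrect sites of $\psi$ is the union of the opened contours;
- $V^c$ is the infinite cell of $\psi$.

Let $W_m$ be the set of sites of $V$ that are $m$-correct for $\psi$. Then $\Gamma$ and the $W_m$ partition $V$. Moreover $\partial V\subset\Gamma$ and $\sum_m|\partial W_m|\le3^d|\Gamma|$.

Given $\psi$, the configuration $\phi$ is determined by the following pieces.

- Its restriction to $V^c$, extended by $q$. This lies in $\Omega^q_{R_k}(\Lambda\setminus V)$.
- For each $m$, its restriction to the remaining islands in $V$ with label $m$, extended by $m$. This lies in $\Omega^m_{r_m}(W_m)$, because these islands are mutually non-adjacent subsets of $W_m^\circ$ of diameter at most $r_m$.

Each piece agrees with $\phi$ on $B_x$ for all $x$ in its region, $\Lambda\setminus V$ or $W_m$. Hence the probability $\mu[\psi]$ that the skeleton is $\psi$ satisfies
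$$\mu[\psi]\le\frac{Z^q_{R_k}(\Lambda\setminus V)}{Z^q_{R_k}(\Lambda)}\;\exp\Big(\sum_{x\in\Gamma}w_x(\psi)\Big)\prod_mZ^m_{r_m}(W_m).\tag{9}$$

### Step 3. The size of a skeleton

Put
$$\mathcal E=\sum_xe_x(\psi)\ge|\Gamma|,\qquad n=n(\psi)=\Big\lceil\mathcal E+\sum_m|W_m|/r_m\Big\rceil .$$
We show that $\Gamma\cup\{0\}$ lies in a connected set of at most $3n$ sites.

First add the segment from $0$ of length $\operatorname{diam}V$ in the first coordinate direction, which we call "right". It has at most $|\Gamma|$ sites and meets $\gamma(I)$ whenever $0\in I$.

For each $m$, consider the lines in the first direction whose transverse coordinates lie in a translate of $r_m\mathbb Z^{d-1}$. Choose the translate so that these lines contain at most $|W_m|/r_m$ sites of $W_m$.

Let $I$ be an opened island with $0\notin I$, and put $m=m(I)$. Then $|\gamma(I)|>r_m$. Start a path just to the right of a rightmost site of $I$; this starting site is in $W_m$. Move transversally to one of the chosen lines, using at most $r_m$ sites, and then move right along that line. Stop on first hitting $\Gamma$.

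Since $\partial V\subset\Gamma$, the path does stop, and until then it stays in $W_m$. It joins $\gamma(I)$ to a contour that reaches strictly further right. By iteration, every contour is joined to the initial segment. In total we have used at most $3|\Gamma|+\sum_m|W_m|/r_m\le3n$ sites.

Now take $\mathcal A=S\times\{\text{out},\text{wall},\text{in}\}$, with the sum of $D$ and the discrete metric, and $o=(q,\text{out})$. Let $\tau_\psi(x)$ be $\psi_x$ together with "out", "wall" or "in", according as $x$ lies in $V^c$, $\Gamma$ or $V\setminus\Gamma$. Every jump has an endpoint in $\Gamma$, and the variation is at most $\sum_{x\in\Gamma}2d(2e_x+1)\le6dn$. Thus
$$\tau_\psi\in\mathcal T_{6dn},\qquad D(\phi_0,q)\le6dn,\qquad\operatorname{diam}\mathcal C_0\le\operatorname{diam}V\le n.\tag{10}$$

### Step 4. The Peierls estimate

Choose the following Lipschitz functions, none of which depends on $\psi$:

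- $G_o=\log Z^q_{R_k}(\Lambda)$;
- $G_{(a,\text{wall})}=\sum_{x\in\Lambda}\|\eta_x\|_\infty$ for every $a\in S$;
- for $m\in Q$, $G_{(m,\text{in})}$ is given by Lemma 5 for $(m,r_m)$ and the box $\Lambda$;
- all other $G_a$ are zero.

Apply (2) to $V$ and $\Lambda\setminus V$, and take the conditional expectation of the logarithm given $\eta_{V^c}$. Then use $Z^q_{R_k}\ge Z^q_{r_q}$ and (3). This gives
$$\log\frac{Z^q_{R_k}(\Lambda\setminus V)}{Z^q_{R_k}(\Lambda)}\le\mathbb E[G_o\mid\eta_{V^c}]-G_o-f^q|V|+Cs|\partial V| .$$
Insert this in (9), together with (4) and the Peierls condition for $\psi$. Using $|f^q|\le Cs$, we get
$$\log\mu[\psi]\le-8\kappa\mathcal E+Cs\,\mathcal E+\sum_m(f^m-f^q)|W_m|+X(\tau_\psi).$$

Every axis-parallel line that meets $V$ meets $\partial V$, so $|V|\le(R_k+1)|\partial V|\le3R_{k-1}\mathcal E$. By (8), the sum over $m$ is at most $6\kappa\mathcal E-\kappa\sum_m|W_m|/r_m$. For $C_0$ large we conclude that
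$$\log\mu[\psi]\le-\kappa n(\psi)/2+X(\tau_\psi).$$

Since $\tau_\psi$ determines $\psi$, Lemma 6 gives
$$\mathbb E\mu\big(\phi_0\ne q,\ n(\psi)=n\big)\le e^{Cn-\kappa n/4}+\mathbb P\Big(\max_{\mathcal T_{6dn}}X>\kappa n/4\Big)\le2e^{-c(\beta/s)n^{1/8}} .$$
Summing over $n$ and using (10) yields (1), for $c_0$ small and $C_0$ large. This proves the claim and Theorem 1. ∎

### Proof of Corollary 2

For $\lambda\in\Sigma$, absorb the fields into $\eta$. The moment condition then holds with $s+2a$ in place of $s$. So the sets $\{\lambda:m\text{ is stable}\}$ cover $\Sigma$, and they are closed by continuity in finite volume. Once $C_2$ is fixed, choose $C_1$ so that $\delta\le\min(s/\beta,1/8)$.

*Part 3.* The gradient of the finite-volume free energy is the vector of mean densities. By convexity, its limit points are subgradients of $f$, which gives the first assertion.

Next, translate $\Lambda$ uniformly at random and take a limit point of the joint laws of $(\eta,\phi)$ as $\Lambda$ grows. The limit is stationary. Its conditional law given $\eta$ is almost surely Gibbs, because the Gibbs kernels are local and continuous. The ergodic theorem for $\eta$ gives the density bound.

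*Part 1.* A constant configuration shows that $f\ge-s$ on $\Sigma$. If $m$ is stable, the entropy and energy bounds in the proof of Lemma 5 give $f(\lambda)\le Cs+(1-\delta)\lambda_m$, with $C$ independent of $a$. So for $C_2$ large, $m$ is not stable when $\lambda_m=-a$.

For a probability vector $p$ supported in $P$, put $\lambda_m=a(p_m/\max p-1)$. The closed sets $\{p:m\text{ is stable}\}$, $m\in P$, cover the simplex, and the $m$-th lies in $\{p_m>0\}$. By the Knaster–Kuratowski–Mazurkiewicz lemma they have a common point. No phase outside $P$ is stable there.

*Part 2.* Part 1 provides $\lambda^*$. The inequality follows from Part 3 and the monotonicity of subgradients. If all phases are also stable at $\lambda^*+t$, then $\max t-\min t\le4\delta\|t\|_\infty$. Both points lie in $\Sigma$, so $\min t\le0\le\max t$, and hence $t=0$. ∎

## 4. Layering in $d\ge3$: proof of Theorem 3

The model with heights restricted to $S=Q=\{-M,\dots,M\}$ fits Section 1.2 with $K=3^d$. One value of $s$ works for all $M$, $\alpha\le\alpha_0$ and $|h|\le1$. It remains to identify the stable height.

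We may assume $\varepsilon\le1/100$ and prove the theorem with $10\varepsilon$ in place of $\varepsilon$. Throughout, $\beta$ is large. The symbols $o$, $O$ and $\asymp$ refer to $h\downarrow0$ with $\alpha,\beta$ fixed. Put
$$R=\lceil|\log h|^9\rceil,\qquad b_n=\tfrac v2J^n,\qquad\chi_h(p)=\mathbb E\log(1-p+pe^h\xi_0).$$
The function $\chi_h$ is concave, with $hp-O(p^2)\le\chi_h(p)\le(e^h-1)p$ on $[0,1]$. By Taylor's formula,
$$\chi_h(p)=(e^h-1)p-(\tfrac v2+o(1))p^2\qquad(p,h\to0).\tag{11}$$

From now on, $Z^n(W)$ is the partition function with $\phi=n$ off $W$, and $Z^n(W;\mathcal B)$ is its restriction to an event $\mathcal B$. Without contact weights, we write $Z_0(W)$ for the partition function and $P^n_W$ for the measure.

### 4.1 Contacts

Consider boundary height $n$ on a finite set $W$ with connected complement. Suppose $\phi<n$ on a set $A$ with $|A|\le3$. Let $V_A$ be the union of the components of $\{\phi<n\}$ that meet $A$, together with all sites they separate from infinity.

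Then $V_A\subset W$, and $V_A^c$ is connected. Also $\phi\le n-1$ on $\partial V_A$ and $\phi\ge n$ on $\partial(V_A^c)$. Every component of $V_A$ meets $A$. By (T), $V_A$ has at most $C^p$ possible values of perimeter $p$, where $C=C(d)$.

For arbitrary contact weights and any event $\mathcal B$ depending on $\phi|_V$,
$$\mu^n_W(V_A=V,\ \mathcal B)\le e^{-\beta\operatorname{per}V}\,Z^{n-1}(V;\mathcal B)/Z^n(V).\tag{12}$$
To see this, condition on $\phi$ off $V$ and consider an edge $xy$ with $x\in V$ and $y\notin V$. In the numerator, $|\phi_x-\phi_y|=|\phi_x-(n-1)|+1+|\phi_y-n|$. In the denominator, $|\phi_x-\phi_y|\le|\phi_x-n|+|\phi_y-n|$.

Let $\mathcal G$ be the event that all components of $\{\phi\ne n\}$ have diameter at most $R$. For $A=\{x\}$, (12) also holds for the measure conditioned on $\mathcal G$. Indeed, after any modification of $\phi$ in $V$, a component that meets $V$ lies in $V\cup\mathcal C_x$, where $\mathcal C_x$ is the original component. This set has the same diameter as $\mathcal C_x$, so the denominator is unchanged.

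Let $u_k(n)$ be the supremum of $P^n_W(\phi\le0\text{ on }A)$ over such $W$ and over $A\subset W$ with $|A|=k$. Counting axis-parallel lines shows that sets with at least 2 and at least 3 sites have perimeter at least $4d-2$ and $6d-4$ respectively. So (12) gives
$$u_2(n)\le Ce^{-(4d-2)\beta}u_2(n-1),\qquad u_3(n)\le Ce^{-(6d-4)\beta}u_3(n-1).$$
Since $d\ge3$, it follows that
$$u_2(n)\le J^ne^{-\beta n},\qquad u_3(n)\le J^{2n}e^{-\beta n}.\tag{13}$$

For $k=1$, the set $V=\{x\}$ contributes at most $J^n$, by direct computation. The other sets contribute at most $Ce^{-(2d-2)\beta}Ju_1(n-1)$. By induction,
$$u_1(n)\le\sum_Ve^{-\beta\operatorname{per}V}P^{n-1}_V(\phi_x\le0)\le(1+\varepsilon/2)J^n.\tag{14}$$

**Lemma 7.** Suppose $J^n\le\sqrt h$. Let the contact weight $\zeta_y$ be $e^h\xi_y$ on a deterministic set of sites and $1$ elsewhere. Let $\mu$ be the resulting measure on a box with boundary height $n$, possibly conditioned on $\mathcal G$.

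Let $\pi_1,\pi_2,\pi_3$ be the probabilities that $\phi_x=0$, that $\operatorname{diam}V_{\{x\}}\le R$, and that $V_{\{x\}}$ contains respectively one, two, or at least three contacts. Then, uniformly in all these choices,
$$\pi_1\le(1+\varepsilon)\zeta_xJ^n,\qquad\mathbb E\pi_2^2=o(J^{2n}),\qquad\mathbb E\pi_3=o(J^{2n}).$$
For the conditioned measure, also $\mathbb E\mu(\phi_x\neq n)\le4J$.

*Proof.* Both $h$ and $e^{-\beta n}$ are smaller than every negative power of $R$. For $\operatorname{diam}V\le R$, keep only configurations without contacts. By (14), $Z^n(V)\ge(1-o(1))Z_0(V)$.

Now (12) and (14) give the bound on $\pi_1$. Similarly,
$$\pi_2\le O(1)\,u_2(n-1)\sum_{0<\|y-x\|_\infty\le R}\zeta_x\zeta_y,\qquad\mathbb E\pi_3\le O(R^{2d})\,e^{h(R+1)^d}u_3(n-1),$$
and (13) applies.

Finally, $\mathbb EZ^{n-1}(V)\le e^{h|V|}Z_0(V)$. So, given $\mathcal G$,
$$\mathbb E\mu(\phi_x<n)\le(1+o(1))\sum_Ve^{-\beta\operatorname{per}V}\le2J.$$
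The same argument with $\{\phi>n\}$ and $Z^{n+1}$ bounds $\mathbb E\mu(\phi_x>n)$. ∎

In the other direction, lowering the single site $x$ shows that, for $n\ge1$ and with or without conditioning on $\mathcal G$,
$$\mu(\phi_x=0)\ge\zeta_xJ^n\,\mu(\phi\equiv n\text{ on }B_x).\tag{15}$$

### 4.2 Free energy bounds

**Lemma 8.** Let $m=m(h)$ be the least integer with $(1+10\varepsilon)b_m\le h$, so that $J^m\asymp h$. Then
$$f(h)-f_0\ge\varepsilon hJ^m-o(h^2).$$
In particular, $h_c=0$.

*Proof.* Take boundary height $m$ on a cube $\Lambda$. We first check that
$$Z_0(\Lambda;\mathcal G)\ge Z_0(\Lambda)\exp(-e^{-R}|\Lambda|).\tag{16}$$

Define contours as in Section 3, with $Q=\mathbb Z$. If a plaquette has an edge with nonzero gradient, all its vertices lie in one contour. So the restriction of $\nabla\phi$ to a contour $\gamma$ is the gradient of a function $\phi_\gamma$ supported in $\Lambda$. We have $\phi-m=\sum_\gamma\phi_\gamma$ and $H(\phi)=\sum_\gamma H(\phi_\gamma)$.

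Subtracting the $\phi_\gamma$ with $\operatorname{diam}\gamma>R$ leaves a configuration in $\mathcal G$. Each subtracted function has energy $p\ge cR$, and there are at most $C^p|\Lambda|$ possibilities of energy $p$. Hence
$$Z_0(\Lambda)\le Z_0(\Lambda;\mathcal G)\exp\Big(|\Lambda|\sum_{p\ge cR}C^pe^{-\beta p}\Big),$$
which gives (16).

Now switch on the contact weights one site at a time. This gives
$$\mathbb E\log Z^m(\Lambda;\mathcal G)=\log Z_0(\Lambda;\mathcal G)+\sum_{x\in\Lambda}\mathbb E\chi_h(\pi(x)),$$
where $\pi(x)$ is the contact probability at $x$, given $\mathcal G$, just before the weight at $x$ is switched on.

By (15) and Lemma 7, $\mathbb E\pi(x)\ge(1-\varepsilon)J^m$. Also $\pi(x)=\pi_1+\pi'$, where $\pi_1\le(1+\varepsilon)J^m$ and $\mathbb E\pi'^2=o(h^2)$.

Use (11) when $\pi(x)\le4J^m$. Otherwise $\pi(x)\le2\pi'$, and we use $\chi_h(p)\ge hp-O(p^2)$. We obtain
$$\mathbb E\chi_h(\pi(x))\ge(1-\varepsilon)hJ^m-(1+\varepsilon)^2b_mJ^m-o(h^2)\ge\varepsilon hJ^m-o(h^2).$$
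Since $e^{-R}=o(h^2)$, the lemma follows. ∎

The next lemma refines the bound $f-f_0\le\max_p\chi_h(p)$ of Giacomin and Lacoin (see [L, §5.1]).

**Lemma 9.** Let $\rho_\Lambda=|\Lambda|^{-1}\sum_{x\in\Lambda}\mathbb E\mu^n_\Lambda(\phi_x=0)$. With or without the restriction $|\phi|\le M$,
$$\mathbb E\log Z^n(\Lambda)\le\log Z_0(\Lambda)+|\Lambda|\chi_h(\rho_\Lambda).$$

*Proof.* Work under the joint law of $(\omega,\phi)$, and put $\sigma_x=1_{\{\phi_x=0\}}$. The energy has finite mean, so all entropies are finite. With $I$ denoting mutual information,
$$\mathbb E\log Z^n(\Lambda)=\big[\operatorname{Ent}(\phi)-\beta\mathbb EH(\phi)\big]+\sum_x\mathbb E[\sigma_x\log(e^h\xi_x)]-I(\phi;\omega).$$
The bracket is at most $\log Z_0(\Lambda)$. Independence of the $\omega_x$ gives $I(\phi;\omega)\ge\sum_xI(\sigma_x;\omega_x)$.

Apply the variational principle to the law of $\sigma_x$ given $\omega_x$, relative to its unconditional law. This gives
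$$\mathbb E[\sigma_x\log(e^h\xi_x)]-I(\sigma_x;\omega_x)\le\chi_h(\mathbb E\sigma_x).$$
Concavity of $\chi_h$ finishes the proof. ∎

### 4.3 Conclusion

Fix a small $h_*>0$. For $n\ge0$, let $I_n$ be the set of $h\in(0,h_*]$ at which $n$ is stable in the unrestricted model. By Fatou's lemma, $I_n$ is closed in $(0,h_*]$.

**The sets $I_n$ cover $(0,h_*]$.** Let $f_M$ be the free energy with $|\phi|\le M$. The triangle inequality makes $\log Z^0$ superadditive, so both $f_M$ and $f$ are suprema over cubes. Hence $f_M\uparrow f$.

Theorem 1 gives a stable height $n_M$, and by symmetry we may take $n_M\ge0$. If $n_M\ge1$, then $\rho_\Lambda\le\delta/n_M$, and Lemma 9 gives
$$f_M(h)-f_0\le(e^h-1)\delta/n_M.$$
Since $f(h)>f_0$, the sequence $n_M$ is bounded. Some value $n$ occurs infinitely often, and Fatou's lemma gives $h\in I_n$.

**Locating $I_n$.** Let $h\in I_n$, and let $\rho$ be a limit point of $\rho_\Lambda$ along cubes. Then $\rho$ is a subgradient of $f$ at $h$, and
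$$0<f(h)-f_0\le\chi_h(\rho).$$
By (11) and concavity, $\rho\le(2+o(1))h/v$.

By (15), stability and the Cauchy–Schwarz inequality,
$$\rho\ge J^n\Big(1-\sqrt{(1+v)3^d\delta}\Big)\ge(1-\varepsilon)J^n.$$
For $n=0$ the final bound follows directly from stability. Hence $h\ge(1-2\varepsilon)b_n$.

In particular Lemma 7 applies. Together with the second bound in (1), it gives
$$\rho\le(1+\varepsilon+o(1))J^n+e^{-R^{1/8}}\le(1+\varepsilon)J^n+o(h).$$
So $f(h)-f_0\le2hJ^n+o(h^2)$. Since $4J\le\varepsilon$, Lemma 8 forces $n\le m(h)$. Therefore $J^n\asymp h$, and
$$I_n\subset\big[(1-2\varepsilon)b_n,\ (1+10\varepsilon)b_{n-1}\big],\qquad(1-\varepsilon)J^n\le\rho\le(1+2\varepsilon)J^n.\tag{17}$$

**The transitions.** For large $n$, the interval $[2b_{n+1},b_{n-1}/2]$ is covered by $I_n$ and $I_{n+1}$. Its left endpoint lies in $I_{n+1}$ and its right endpoint in $I_n$. By connectedness there is $h_n\in I_n\cap I_{n+1}$, and (17) gives Part 1.

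Subgradients of $f$ are nondecreasing in $h$. So by (17), if $n'>n$, every point of $I_{n'}$ is at most every point of $I_n$. Since these sets cover $(0,h_*]$, it follows that $I_n=[h_n,h_{n-1}]$. This is Part 2. The subgradients given by (17) at the two endpoints yield Part 3. ∎

## 5. Rounding in $d=2$: proof of Theorem 4

We use boundary height $0$ and restrict heights to $|\phi|\le M$, or to $0\le\phi\le M$ for wetting. Write $Z(W)$ and $\mu_W$ for the partition function and measure. As before, $\log Z$ is superadditive and $f_M\uparrow f$.

Lammers and Ott [LO] proved that, for the SOS model with zero boundary condition on a finite set, $|\phi|$ satisfies the FKG lattice condition. This condition is preserved by single-site weights depending on $|\phi_x|$. For wetting, the FKG lattice condition is classical.

One consequence is that, for every finite $A$ and every $\beta$,
$$Z_0(A)\le e^{f_0(\beta)|A|}.\tag{18}$$
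Indeed, by FKG the ratio $Z_0(A\cup\{x\})/Z_0(A)=1/P^0_{A\cup\{x\}}(\phi_x=0)$ increases with $A\not\ni x$. Add sites in lexicographic order. Each ratio is at most its limit as $A$ increases to the whole lexicographic past of $x$. Applying the same decomposition to large squares identifies this limit as $e^{f_0}$.

Fix $h_0>h_c$.

**Lemma 10.** There are $C$, $M_0$ and a neighbourhood of $h_0$ such that, for all $h$ in this neighbourhood and all $M\ge M_0$, along squares,
$$\limsup_\Lambda|\Lambda|^{-1}\sum_{x\in\Lambda}\mathbb E\mu_\Lambda[\phi_x^2]\le C.$$

*Proof.* Constants here may depend on $\alpha$, $\beta$, $h_0$ and the disorder law, but not on $M$.

The function $f_0$ is continuous in $\beta$. So we can choose $c\in(0,\beta)$, a square $\Delta$ and $M_0$ such that
$$\mathbb E\log Z(\Delta)>g|\Delta|,\qquad g:=f_0(\beta-c)+c,$$
for $M=M_0$ and some $h<h_0$. The variable $Z(\Delta)$ is bounded below by a positive constant. Hence $\mathbb EZ(\Delta)^{-\theta}\le e^{-\theta g|\Delta|}$ for some small $\theta\in(0,1)$. This persists for larger $h$ and $M$.

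Tile the plane by translates of $\Delta$. Split a finite set $A$ into whole tiles and at most $|\Delta|\operatorname{per}A$ single sites. Each single site has $Z\ge e^{-4\beta}$. By superadditivity and independence,
$$\mathbb EZ(A)^{-\theta}\le\exp(-\theta g|A|+C\operatorname{per}A).\tag{19}$$

Define
$$\phi^{(k)}=\operatorname{sgn}(\phi)(|\phi|-k)_+,\qquad T_k=\#\{|\phi|\ge k\}+H(\phi^{(k)}),$$
$$p_l=\operatorname{per}\{\phi\ge l\}+\operatorname{per}\{\phi\le-l\}.$$
Then $H(\phi^{(k)})=\sum_{l>k}p_l$, and $T_k$ is nonincreasing in $k$. We claim that there is $C'$ such that, for all $l\ge1$ and $0<b\le1$,
$$\mathbb E\mu_\Lambda\big(p_l+p_{2l}\le b|\Lambda|,\ T_{2l}\ge t|\Lambda|\big)\to0\qquad\text{if }t\ge C'b^{3/4}.\tag{20}$$

Fix the four sets $\{\pm\phi\ge l\}$ and $\{\pm\phi\ge2l\}$. They are determined by their boundary edges, so there are at most $\exp(Cb^{3/4}|\Lambda|)$ choices. Put $A=\{|\phi|\ge2l\}$, and fold the surface at heights $\pm l$:
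$$\tilde\phi=\operatorname{sgn}(\phi)\big(l-\big||\phi|-l\big|\big)_+ .$$
The function $\tilde\phi$ vanishes on $A$ and has the same contacts as $\phi$ in $\Lambda\setminus A$. The function $\phi^{(2l)}$ vanishes off $A$. Together with the four sets, they determine $\phi$. Moreover $H(\phi)\ge H(\tilde\phi)+H(\phi^{(2l)})$, and on the event in (20) we have $H(\phi^{(2l)})\ge t|\Lambda|-|A|$.

By (18) at inverse temperature $\beta-c$, the total weight of these configurations is at most $Z(\Lambda\setminus A)e^{g|A|-ct|\Lambda|}$. By superadditivity, their probability is at most $e^{g|A|-ct|\Lambda|}/Z(A)$.

A probability is at most its $\theta$-th power. So (19) bounds its expectation by $\exp((Cb-\theta ct)|\Lambda|)$. Summing over the four sets proves (20).

Write $T_k\preceq t$ if $\mathbb E\mu_\Lambda(T_k>t|\Lambda|)\to0$. Since $Z(\Lambda)\ge e^{-4\beta|\Lambda|}$, we have $\mathbb E\mu_\Lambda[e^{\beta H/2}]\le e^{C|\Lambda|}$, and hence $T_1\preceq C$.

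If $T_k\le t|\Lambda|$, then some $l\in(k,2k]$ has $p_l+p_{2l}\le2t|\Lambda|/k$. Thus for $2t\le k$, (20) gives
$$T_k\preceq t\quad\Longrightarrow\quad T_{4k}\preceq C'(2t/k)^{3/4}.$$
So a bound $T_k\preceq Ck^{-a}$ for all $k$ improves to one with exponent $\frac34(a+1)$. Four iterations from $a=0$ give an exponent larger than $2$. Finally, use $\sum_x\phi_x^2\le\sum_{k\le M}2k\,\#\{|\phi|\ge k\}$. ∎

**Two approximating systems.** Put $h_j^\pm=h_0\pm1/j$. Choose $M_j$, and then a side length $L_j\ge jM_j$, so large that:

- the expected finite-volume free energies at $h_0$ and $h_j^\pm$ are within $j^{-2}$ of $f$;
- the averages in Lemma 10 at $h_j^\pm$ are at most $C+1$.

By convexity, the mean contact densities $\rho_j^\pm$ at $h_j^\pm$ satisfy
$$\rho_j^+-\rho_j^-\ge f'(h_0+)-f'(h_0-)-4/j.\tag{21}$$

Let $\langle\cdot\rangle$ denote the average over squares $\Lambda\ni0$ of side $L_j$. Let $F^\pm_\Lambda$ and $\mu_\Lambda^\pm$ be the log-partition functions and measures at $h_j^\pm$. For finite $W$ and sites $x$, put
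$$Y_j(W)=\big\langle\mathbb E[F^+_\Lambda-F^-_\Lambda\mid\omega_W]-\mathbb E[F^+_\Lambda-F^-_\Lambda]\big\rangle,\qquad z_{j,x}=\big\langle\mu^+_\Lambda[|\phi_x|]+\mu^-_\Lambda[|\phi_x|]\big\rangle .$$

Adding $x$ to $W$ changes $Y_j(W)$ by at most $2(|\log\xi_x|+\mathbb E|\log\xi_x|)$. Together with Lemma 10, this shows that these variables are bounded in $L^2$. Pass to a subsequence along which they all converge weakly, with limits $Y(W)$ and $z_x$.

The limits are translation covariant, because $M_j/L_j\to0$. The increment bound persists, and $\mathbb E[Y(W')\mid\omega_W]=Y(W\cap W')$.

**An upper bound.** For $W\subset\Lambda$, decoupling $W$ from $\Lambda\setminus W$ raises the energy of each edge $xy$ with $x\in W$, $y\notin W$ by at most $2|\phi_x|$. By Jensen's inequality,
$$0\le\log Z(\Lambda)-\log Z(W)-\log Z(\Lambda\setminus W)\le8\beta\sum_{x\in\partial W}\mu_\Lambda[|\phi_x|].$$
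The values of $\log Z(W)$ at $h_j^\pm$ differ by at most $2|W|/j$, and $Z(\Lambda\setminus W)$ is independent of $\omega_W$. In the limit,
$$|Y(W)|\le8\beta\sum_{x\in\partial W}\big(\mathbb E[z_x\mid\omega_W]+\mathbb Ez_x\big).$$

Take $W=W_\ell=\{1,\dots,\ell\}^2$. By the $L^1$ ergodic theorem along each side, the right side divided by $\ell$ converges in $L^1$ to a constant. So for some $C$,
$$\mathbb P(|Y(W_\ell)|\le C\ell)\to1.\tag{22}$$

**A central limit theorem.** Let finite sets $A$ increase to the lexicographic past of $0$. Then $Y(A\cup\{0\})-Y(A)$ is an $L^2$-bounded martingale, so it converges to some $\Delta_0$. The translates $\Delta_x$ are stationary martingale differences for the lexicographic order, and $\mathbb E[\Delta_0\mid\omega_0]=Y(\{0\})$.

Telescope $Y(W_\ell)$ in lexicographic order. By orthogonality,
$$\Big\|Y(W_\ell)-\sum_{x\in W_\ell}\Delta_x\Big\|_2=o(\ell).$$
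The ergodic theorem gives $\ell^{-2}\sum_{W_\ell}\Delta_x^2\to\mathbb E\Delta_0^2$. Also $\ell^{-1}\max_{W_\ell}|\Delta_x|\to0$ in $L^2$. Under these two conditions, the martingale central limit theorem [M] shows that $Y(W_\ell)/\ell$ converges in law to $N(0,\mathbb E\Delta_0^2)$.

By (22) the variance is zero. Hence $Y(\{0\})=0$.

**Conclusion.** Let $\pi^\pm$ be the contact probability at $0$ in the two systems when the weight at $0$ is replaced by $1$. These are independent of $\omega_0$, and $\pi^+\ge\pi^-$ by FKG. Put
$$\Psi(p)=\operatorname{Cov}\big(\log\xi_0,\ \log(1-p+pe^{h_0}\xi_0)\big).$$
The function $\Psi$ is continuous on $[0,1]$. It is strictly increasing, because $\xi_0$ is non-constant and, for $p>p'$, the ratio $(1-p+pz)/(1-p'+p'z)$ increases strictly in $z$.

The dependence of $F^\pm_\Lambda$ on $\omega_0$ is through the term $\log(1-\pi^\pm+\pi^\pm e^{h_j^\pm}\xi_0)$. Therefore
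$$\big\langle\mathbb E[\Psi(\pi^+)-\Psi(\pi^-)]\big\rangle=\mathbb E[Y_j(\{0\})\log\xi_0]+o(1)\longrightarrow0 .$$
So $\pi^+-\pi^-\to0$ in probability, jointly over $\Lambda$ and $\omega$.

The contact probability at $0$ is $\pi e^h\xi_0/(1-\pi+\pi e^h\xi_0)$, whose mean over $\xi_0$ is jointly continuous in $(\pi,h)$. Hence $\rho_j^+-\rho_j^-\to0$. By (21), $f$ is differentiable at $h_0$. A differentiable convex function is $C^1$, which proves Theorem 4. ∎
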